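# The discrete Fréchet distance under translation in O(m²n²) time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the discrete Fréchet distance under translation between planar sequences of $m$ and $n$ points in $O(m^2n^2)$ expected time. For $m=n$ this improves the best previous bound, $\tilde O(n^{14/3})$, to $O(n^4)$ and matches the exponent of the known conditional lower bound. The main tool is a near-linear-size summary of reachability in a monotone plane graph that can be recompressed repeatedly. It also solves offline dynamic grid reachability in polylogarithmic amortized time.

## 1. Introduction

Let $P=(p_1,\dots,p_m)$ and $Q=(q_1,\dots,q_n)$ be sequences in Euclidean space $\mathbb R^d$. The *directed grid* has vertex set $[m]\times[n]$ and edges from $(i,j)$ to $(i+1,j)$, $(i,j+1)$ and $(i+1,j+1)$. Put $s=(1,1)$ and $t=(m,n)$. The *discrete Fréchet distance under translation* is

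$$\delta^*=\min_{\tau\in\mathbb R^d}\ \min_{\pi}\ \max_{(i,j)\in\pi}\|p_i-q_j-\tau\|,$$

where $\pi$ ranges over the $s$–$t$ paths of the grid.

### Previous results

The following bounds were known in the plane. The notation $\tilde O$ hides polylogarithmic factors.

| Authors | Time |
|---|---|
| Jiang, Xu and Zhu [13] | $O(m^3n^3\log(m+n))$ |
| Ben Avraham, Kaplan and Sharir [2] | $O(m^3n^2(1+\log(n/m))\log(m+n))$ for $m\le n$ |
| Bringmann, Künnemann and Nusser [4] | $\tilde O(n^{14/3})$ for $m=n$ |

On the line, the best bounds were $O(m^2n(1+\log(n/m)))$ for $m\le n$ [11], and $\tilde O(n^{8/3})$ for $m=n$ by the method of [4] (see [3]).

The algorithm of [4] solves offline dynamic reachability in a square grid with $N$ vertices in $\tilde O(N^{1/3})$ amortized time per update. Karczmarz and Włodarczyk [14] recently obtained $\tilde O(N^{0.49})$ for general planar digraphs. They point out that a bound of $N^{o(1)}$ would give an $n^{4+o(1)}$ algorithm for our problem.

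The paper [4] also reduces 4-Orthogonal Vectors, with $M$ vectors of dimension $D$, to planar instances with $O(MD)$ points. Hence an $O(n^{4-\varepsilon})$ algorithm would decide satisfiability of any CNF formula $F$ on $\nu$ variables in time $2^{(1-\varepsilon/4)\nu}|F|^{O(1)}$. This implication holds for unrestricted clause width, which the recently announced refutations of fixed-width SETH do not by themselves cover (see [15]). Closing the gap between the exponents $4$ and $14/3$ was posed as an open problem in [4].

### New results

**Theorem 1.** In the plane, $\delta^*$ can be computed by a Las Vegas algorithm in $O(m^2n^2)$ expected time and $\tilde O(mn)$ space.

**Theorem 2.** For every fixed $d\ge1$, $\delta^*$ can be computed deterministically in $O((mn)^d\log^7(mn))$ time.

Neither theorem assumes general position.

A *monotone plane graph* is a simple digraph given with a crossing-free straight-line drawing in which the vertices have distinct $x$-coordinates and all edges point to the right. The directed grid is an example: place $(i,j)$ at $(in+j,\,j)$, which is an invertible linear image of the usual drawing.

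**Theorem 3.** Let $G$ be a monotone plane graph with $N$ vertices, each active or inactive. Suppose $U$ operations are given in advance. Each activates a vertex, deactivates a vertex, or asks whether there is a path of active vertices from one specified vertex to another. All queries can be answered deterministically in $O((N+U)\log^4N)$ time.

### Approach and credit

We summarize reachability among $k$ chosen vertices, called terminals, by keeping only a few of the edges that cross each of a set of vertical lines. Reachability from a terminal to such an edge is described by three inequalities. This description (Lemma 5) is due to [4], extending [1, 2].

Two steps are new. First, $O(k\log k)$ crossing edges per line suffice, and they can be selected from the inequalities alone (Lemma 6). Second, the selected edges still suffice after terminals are activated, and the inequalities can be recomputed without looking at the graph (Section 2.3). The summary can therefore be recompressed any number of times.

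Near-linear summaries of planar reachability already follow from Thorup's work [17]. The obstacle has been to recompress them; see the discussion in [14].

Our other tools are classical: recursion over time [10], parametric search [16], hierarchical cuttings [7], random sampling [6, 8], and packing small integers into words.

**Conventions.** We use the real RAM customary for parametric search, in which roots of constant-degree polynomials can be computed and compared in constant time. We also use the standard operations on integers of $O(\log N)$ bits, where $N$ is the number of graph vertices. Throughout, $\log x$ means $\log_2\max(2,x)$.

## 2. Reachability sketches

Fix a monotone plane graph $G$ with vertex set $V$ and $|V|=N$. Write $u<v$ if $u$ is to the left of $v$.

For $X\subseteq V$, an *$X$-path* is a directed path with at least one edge whose interior vertices all lie in $X$. Its endpoints are unrestricted. Write $u\to_Xv$ if there is an $X$-path from $u$ to $v$.

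A *state* is a pair $(X,T)$ of subsets of $V$, not necessarily disjoint. The elements of $T$ are *terminals*. A *refinement* is specified by two sets $Y,T'\subseteq T$ and leads to the state $(X\cup Y,T')$.

**Proposition 4.** A state with $k$ terminals can be represented by a *sketch* of size $O(k\log k\log N)$ so that:

(a) A sketch of $(\emptyset,V)$ can be built in $O(N\log N)$ time.

(b) From a sketch of $(X,T)$ and sets $Y,T'\subseteq T$, a sketch of $(X\cup Y,T')$ can be built in $O(k\log^2k\log N)$ time.

(c) From a sketch of $(X,T)$, the Boolean matrix of $\to_X$ on $T$ can be computed in $O(k\log^2k\log N+k^2)$ time.

The rest of this section proves the proposition.

### 2.1 Gates and labels

Take a complete binary tree of height $h=\lceil\log N\rceil$ whose first $N$ leaves are the vertices in increasing order. For an internal node $b$, let $L_b$ and $R_b$ be the sets of vertices below its left and right child. If both are nonempty, fix a vertical line $\lambda_b$ strictly between them.

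A *gate* of $b$ is an edge from $L_b$ to $R_b$. The gates cross $\lambda_b$ at distinct points, and we order them from bottom to top. A path from $L_b$ to $R_b$ stays in $L_b\cup R_b$ and uses exactly one gate of $b$.

Let $u\in L_b$, $v\in R_b$, and let $g$ be a gate of $b$. Write $u\to_Xg$ if some $X$-path starts at $u$ and has last edge $g$. Write $g\to_Xv$ if some $X$-path has first edge $g$ and ends at $v$. Then $u\to_Xv$ if and only if $u\to_Xg\to_Xv$ for some gate $g$.

**Lemma 5** (cf. [4]). Let $u'\le u$ be in $L_b$, and let $g_1\le g\le g_2$ be gates of $b$. If $u\to_Xg_1$, $u\to_Xg_2$ and $u'\to_Xg$, then $u\to_Xg$.

*Proof.* Let $\pi_1,\pi_2,\pi'$ be witnessing paths. They are $x$-monotone curves. If $\pi'$ passes through or above $u$, then it meets $\pi_2$ at or before $\lambda_b$, because $g\le g_2$. Otherwise it meets $\pi_1$ at or before $\lambda_b$. Call the path it meets $\pi_i$, and let $z$ be their leftmost common point.

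If $z$ were interior to an edge, planarity would put that edge on both paths, and its tail would be an earlier common point. So $z$ is a vertex of both paths, to the left of $\lambda_b$.

Follow $\pi_i$ up to $z$ and then follow $\pi'$. Every interior vertex of the resulting path is interior to $\pi_i$ or to $\pi'$. So it is an $X$-path from $u$ with last edge $g$. ∎

Now fix a state $(X,T)$ with $|T|=k$. Call $b$ *live* if $T$ meets both $L_b$ and $R_b$, and put $k_b=|T\cap(L_b\cup R_b)|$. Note that

$$\sum_b k_b\le kh. \tag{1}$$

A set $W$ of gates of $b$ is *sufficient* if, whenever $u\in T\cap L_b$, $v\in T\cap R_b$ and $u\to_Xv$, some $g\in W$ satisfies $u\to_Xg\to_Xv$. The *labels* of $W$ are the following.

- For $u\in T\cap L_b$: the smallest interval $I(u)$ of $W$ containing $\{g\in W:u\to_Xg\}$.
- For $v\in T\cap R_b$: the smallest interval $I(v)$ of $W$ containing $\{g\in W:g\to_Xv\}$.
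- For $g\in W$: the terminals $\ell(g)=\min\{u\in T\cap L_b:u\to_Xg\}$ and $r(g)=\max\{v\in T\cap R_b:g\to_Xv\}$.

Intervals may be empty, $\min\emptyset=+\infty$, and $\max\emptyset=-\infty$. By Lemma 5 and its mirror image, for all such $u,v,g$,

$$\begin{aligned}u\to_Xg&\iff g\in I(u)\text{ and }\ell(g)\le u,\\ g\to_Xv&\iff g\in I(v)\text{ and }r(g)\ge v.\end{aligned} \tag{2}$$

**Definition.** A *sketch* of $(X,T)$ consists of the sorted list $T$ and, for every live node $b$, a sufficient set $W_b$ with its labels, where $|W_b|\le Ck_b\log k_b$. Here $C$ is a sufficiently large absolute constant. In the labels, terminals are represented by their ranks in $T$ and gates by their ranks in $W_b$. Each rank has $O(\log k)$ bits.

The size bound in Proposition 4 follows from (1).

**Proof of Proposition 4(a).** Let $W_b$ consist of all gates of $b$. By planarity, $|W_b|\le3k_b$. Since $X=\emptyset$, the labels $\ell(g)$ and $r(g)$ are the endpoints of $g$, and $I(y)$ is spanned by the gates incident to $y$. Each edge is a gate of exactly one node, so sorting and labelling take $O(N\log N)$ time. ∎

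We will exploit (2) through a standard range-searching fact.

**(R)** Given $p$ weighted points in the plane and $q$ weighted ranges of the form $I\times(-\infty,u]$, where $I$ is an interval, one can find in $O((p+q)\log(p+q))$ time a minimum-weight point in every range and a minimum-weight range containing every point.

Both tasks are solved by a sweep with a segment tree on the first coordinate. Sweep upward and insert points for the first task. Sweep downward and insert ranges for the second. Maxima and mirrored ranges are handled in the same way.

### 2.2 Few gates suffice

**Lemma 6.** Let $b$ be live, and let $W$ be a sufficient set of any size, given with its labels. In time $O((|W|+k_b\log k_b)\log(|W|+k_b))$ one can compute:

(i) a sufficient set $W'\subseteq W$ with $|W'|\le Ck_b\log k_b$, together with its labels;

(ii) an acyclic digraph $H_b$ of size $O(k_b\log k_b)$ in which each $u\in T\cap L_b$ is a source, each $v\in T\cap R_b$ is a sink, and $u$ reaches $v$ if and only if $u\to_Xv$.

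*Proof.* The ends of the $k_b$ intervals $I(y)$ cut $W$ into at most $2k_b+1$ runs, so that each $I(y)$ is a union of runs. Build a balanced binary tree on the runs. Its nodes correspond to intervals of $W$, which we call *canonical*. Any two canonical intervals are nested or disjoint.

The *pieces* of $I(y)$ are the maximal canonical intervals contained in it. They partition $I(y)$, and there are $O(\log k_b)$ of them. Their proper ancestors lie on two root-to-leaf paths. So only $O(\log k_b)$ canonical intervals contain a piece of $I(y)$.

Select gates as follows, skipping any selection that has no candidate.

- For $u\in T\cap L_b$ and a piece $J$ of $I(u)$, let $\gamma(u,J)$ maximize $r(g)$ among the gates $g\in J$ with $\ell(g)\le u$.
- For $v\in T\cap R_b$ and a piece $J'$ of $I(v)$, let $\gamma(v,J')$ minimize $\ell(g)$ among the gates $g\in J'$ with $r(g)\ge v$.

These $O(k_b\log k_b)$ gates can be found by (R).

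*Claim.* We have $u\to_Xv$ if and only if there are pieces $J$ of $I(u)$ and $J'$ of $I(v)$ such that

- (A) $J\subseteq J'$ and $r(\gamma(u,J))\ge v$, or
- (B) $J'\subseteq J$ and $\ell(\gamma(v,J'))\le u$.

If (A) holds, then $g=\gamma(u,J)$ lies in $I(u)\cap I(v)$ and satisfies $\ell(g)\le u$ and $r(g)\ge v$. By (2), $u\to_Xg\to_Xv$. Case (B) is symmetric.

Conversely, suppose $u\to_Xv$. Since $W$ is sufficient, some $g\in W$ has $u\to_Xg\to_Xv$. Let $J$ and $J'$ be the pieces of $I(u)$ and $I(v)$ that contain $g$. They intersect, so they are nested. If $J\subseteq J'$, use the fact that $g$ is a candidate for $\gamma(u,J)$. This gives $r(\gamma(u,J))\ge r(g)\ge v$, which is (A). If $J'\subseteq J$, we get (B) in the same way. This proves the claim.

For (i), let $W'$ be the set of selected gates. The proof of the claim shows that it is sufficient. The labels $\ell$ and $r$ do not change. The new interval of $u\in T\cap L_b$ runs from the first to the last $g\in W'\cap I(u)$ with $\ell(g)\le u$. These gates are found by (R), and the right side is symmetric.

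For (ii), we encode (A) as follows. For each canonical interval $J'$, list in decreasing order the terminals $v\in T\cap R_b$ for which $J'$ is a piece of $I(v)$. Create a directed chain with one new vertex per listed terminal, and an arc from each new vertex to its terminal.

Next consider each $u\in T\cap L_b$ and each canonical $J'$ that contains a piece of $I(u)$. Compute the maximum of $r(\gamma(u,J))$ over the pieces $J\subseteq J'$ of $I(u)$. Add an arc from $u$ to the first vertex on the chain of $J'$ whose terminal is at most this maximum, if there is one.

Now $u$ reaches $v$ exactly when (A) holds for some pair of pieces. Each terminal accounts for $O(\log k_b)$ vertices and arcs and, using binary search, $O(\log^2k_b)$ time. Encode (B) by the mirror construction on separate new vertices. ∎

**Proof of Proposition 4(c).** Build all the graphs $H_b$. By (1), this takes $O(k\log^2k\log N)$ time.

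Suppose the two sides of $b$ contain $p$ and $q$ terminals, with $p\le q$. Propagate $p$-bit vectors through $H_b$, forward or backward, starting from the smaller side. This yields all $pq$ matrix entries for pairs separated at $b$. Since $k_bp\le2pq$ and $k\le N$, the time is

$$O\bigl(k_b\log k\,(1+p/\log N)+pq\bigr)=O(k_b\log k+pq).$$

Every pair of terminals is separated at exactly one live node, so the products $pq$ sum to $\binom k2$. ∎

### 2.3 Refining a sketch: proof of Proposition 4(b)

Put $X'=X\cup Y$. A node that is live for $T'$ is also live for $T$.

**Step 1: the old gates remain sufficient.** Take an $X'$-path from $u\in T'\cap L_b$ to $v\in T'\cap R_b$, and cut it at all its interior vertices in $Y$. Since $Y\subseteq T$, the parts are $X$-paths between vertices of $T$. One part goes from some $u_0\in T\cap L_b$ to some $v_0\in T\cap R_b$.

Since $W_b$ is sufficient for $(X,T)$, we can replace that part by an $X$-path from $u_0$ to $v_0$ through a gate of $W_b$. The result is again an $X'$-path. So $W_b$ is sufficient for $(X',T')$.

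**Step 2: a graph representing $\to_{X'}$.** Build all the graphs $H_b$ for the old state. Give every $y\in T$ two copies, $y^{\rm in}$ and $y^{\rm out}$. In each $H_b$, identify the left terminals with their out-copies and the right terminals with their in-copies. Add an arc from $y^{\rm in}$ to $y^{\rm out}$ for every $y\in Y$. Call the resulting graph $H$.

By (1), $H$ has size $O(kh\log k)$. It is acyclic, because every passage through an $H_b$ leads to a larger terminal. Cutting paths as in Step 1 shows that, for $u,v\in T$,

$$u^{\rm out}\text{ reaches }v^{\rm in}\text{ in }H\iff u\to_{X'}v.$$

**Step 3: a propagation primitive.** Suppose we are given values $\xi_j(y)$ for $y\in T$ and $1\le j\le h$, each either $\infty$ or an integer of $O(\log k)$ bits. We show how to compute, for all $u\in T$ and all $j$,

$$\min\{\xi_j(y):y\in T,\ u\to_{X'}y,\ u\text{ and }y\text{ have the same depth-}j\text{ ancestor}\} \tag{3}$$

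in $O(kh\log^2k)$ total time.

Number from left to right the depth-$j$ nodes that have a terminal below them. Let $\nu_j(y)\le k$ be the number of the ancestor of $y$. Give $y$ the key $(\nu_j(y),\xi_j(y))$, ordered lexicographically.

If $u\to_{X'}y$, then $\nu_j(y)\ge\nu_j(u)$. So the least key over *all* $y$ with $u\to_{X'}y$ determines (3). If this key exists and its first component is $\nu_j(u)$, then (3) is its second component. Otherwise (3) is $\infty$.

These least keys are found for all $j$ together by one pass through $H$ in reverse topological order. Each arc requires one coordinatewise minimum of two vectors of $h$ keys. A key has $O(\log k)$ bits, so a vector fits in $O(\log k)$ words. The coordinatewise minimum takes constant time per word: put a guard bit above each field, subtract, and expand the surviving guard bits into a selection mask. The total time is $O(kh+|H|\log k)=O(kh\log^2k)$.

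By symmetry, we can also compute maxima, and we can replace $u\to_{X'}y$ by $y\to_{X'}u$ in (3).

**Step 4: the new labels.** We compute the labels $I',\ell',r'$ of each $W_b$ for the state $(X',T')$. We describe the left side; the right side is its mirror image.

Let $u\in T\cap L_b$ and $g\in W_b$. Cutting a path at its last interior vertex in $Y$, if it has one, gives

$$u\to_{X'}g\iff u\to_Xg\ \text{ or }\ u\to_{X'}y\to_Xg\text{ for some }y\in Y\cap L_b. \tag{4}$$

So $I'(u)$ is the smallest interval that contains $I(u)$ and all $I(y)$ with $y\in Y\cap L_b$ and $u\to_{X'}y$.

To find the lower ends of these intervals, use Step 3 with the following values. If $b$ is a live node of depth $j-1$ and $y\in Y\cap L_b$ has a nonempty interval $I(y)$ at $b$, let $\xi_j(y)$ be the lower end of that interval. All other values are $\infty$. One call handles all nodes $b$. A second call gives the upper ends.

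Next, for $y\in T\cap L_b$ define

$$\mu_b(y)=\min\{u\in T'\cap L_b:\ u=y,\text{ or }(y\in Y\text{ and }u\to_{X'}y)\}.$$

All these values follow from one reversed call of Step 3, in which $\xi_j(u)$ is the rank of $u$ if $u\in T'$ and is $\infty$ otherwise. By (4), and by (2) for the old state,

$$\ell'(g)=\min\{\mu_b(y):y\in T\cap L_b,\ g\in I(y),\ \ell(g)\le y\}.$$

By (R), this can be evaluated for all $g\in W_b$ in $O(k_b\log^2k)$ time.

**Step 5: pruning.** Discard the nodes that are not live for $T'$. At every remaining node, apply Lemma 6(i) to $W_b$ in the state $(X',T')$. Finally, update all ranks. The result is a sketch of $(X',T')$.

By (1), each step takes $O(kh\log^2k)$ time. ∎

## 3. Offline reachability: proof of Theorem 3

Split the operations into batches of at most $N$. For an interval $\sigma$ of operations, let $T_\sigma$ be the set of vertices mentioned in $\sigma$, so that $|T_\sigma|\le2|\sigma|$. All other vertices keep their status during $\sigma$. Let $X_\sigma$ be the set of active vertices outside $T_\sigma$.

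The state $(X_\sigma,T_\sigma)$ of a whole batch is a refinement of $(\emptyset,V)$. If $\sigma'$ is a half of $\sigma$, then $T_{\sigma'}\subseteq T_\sigma$ and $X_{\sigma'}=X_\sigma\cup Y$. Here $Y$ consists of the vertices of $T_\sigma\setminus T_{\sigma'}$ that are active when $\sigma'$ starts. So the state of $\sigma'$ is a refinement of the state of $\sigma$.

Halve each batch recursively, in chronological order, and keep the current statuses in an array. Each set $Y$ can be read from this array in $O(|T_\sigma|)$ time.

When $\sigma$ is a single query $(u,v)$, the answer is yes exactly when both vertices are active and either $u=v$ or $u\to_{X_\sigma}v$. Proposition 4(c) decides this.

By Proposition 4, each of the $O(\log N)$ recursion levels of a batch costs $O(N\log^3N)$. There are $\lceil U/N\rceil$ batches, which gives the stated time. The working space is $\tilde O(N)$. ∎

## 4. Any fixed dimension: proof of Theorem 2

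From now on $G$ is the directed grid and $N=mn\ge2$. For $v=(i,j)$ put $c_v=p_i-q_j$, and let $\mathcal C$ be the set of distinct points $c_v$.

Call a subset of $\mathbb R^d$ *feasible* if, for some $s$–$t$ path $\pi$, it contains $c_v$ for every $v\in\pi$. Then $\delta^*$ is the least radius of a feasible closed ball. We have $\delta^*=0$ exactly when $\{c_s\}$ is feasible, which can be tested in $O(N)$ time. So assume $\delta^*>0$.

For $c\in\mathcal C$, let $\rho(c)$ be the least radius of a feasible closed ball with $c$ on its boundary, or $\infty$ if there is none. The minimum is attained, because for each path the admissible centers form a closed polyhedron. An optimal ball has a point of $\mathcal C$ on its boundary, so

$$\delta^*=\min_{c\in\mathcal C}\rho(c). \tag{5}$$

Enlarging a ball by a homothety centered at one of its boundary points gives a superset of the ball. Therefore a feasible ball of radius exactly $\delta$ with $c$ on its boundary exists if and only if $\delta\ge\rho(c)$.

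**Lemma 7.** For fixed $d\ge2$, each value $\rho(c)$ can be computed deterministically in $O(N^{d-1}\log^7N)$ time.

*Proof.* Move the origin to $c$. The ball with center $\tau$ and radius $\|\tau\|$ contains $c_v$ exactly when $\tau$ lies in

$$K_v=\{\tau:2\langle\tau,c_v\rangle\ge\|c_v\|^2\}.$$

This is a closed halfspace, or all of $\mathbb R^d$ if $c_v=0$. Let $\Sigma$ be the sphere $\|\tau\|=\delta$. Then $\rho(c)\le\delta$ if and only if the set $K_\pi=\Sigma\cap\bigcap_{v\in\pi}K_v$ is nonempty for some $s$–$t$ path $\pi$.

*Reduction to circles.* Consider every set $S$ of at most $d-2$ vertices whose vectors $c_v$ are linearly independent. Put $F_S=\bigcap_{v\in S}\partial K_v$, with $F_\emptyset=\mathbb R^d$. Choose a two-dimensional plane $\Pi_S\subseteq F_S$ through the point of $F_S$ nearest the origin. This gives $O(N^{d-2})$ planes, independent of $\delta$. For $d=2$ the only plane is $\mathbb R^2$.

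We claim that every nonempty $K_\pi$ meets one of these planes. Among the sets $S\subseteq\pi$ as above with $K_\pi\cap F_S\ne\emptyset$, take a maximal one. If $|S|=d-2$, then $\Pi_S=F_S$ and we are done.

Otherwise, $\Sigma\cap F_S$ is a point or a sphere of dimension at least two. It is connected and it meets $\Pi_S$. Consider any $v\in\pi$. If $c_v$ is in the span of the vectors of $S$, then $\langle\tau,c_v\rangle$ is constant on $F_S$, so $F_S\subseteq K_v$. If not, maximality of $S$ implies that the inequality defining $K_v$ is strict on $K_\pi\cap F_S$.

So $K_\pi\cap F_S$ is nonempty, open and closed in $\Sigma\cap F_S$. It therefore equals $\Sigma\cap F_S$, which proves the claim.

*Testing whether $\rho(c)\le\delta$.* Each nonempty set $\Sigma\cap\Pi_S$ is a circle, possibly of radius zero. Parametrize it by an angle in $[0,2\pi]$. Each $K_v$ corresponds to at most two disjoint closed intervals of angles.

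Sort the endpoints of these intervals. Break ties by putting left endpoints first, and then by index. Activate $v$ at each of its left endpoints, deactivate it at each of its right endpoints, and ask for an active $s$–$t$ path after every update.

Every active set that occurs is contained in $\{v:\tau\in K_v\}$ for some $\tau$ on the circle, and every nonempty set of this form occurs. So some query succeeds exactly when the circle meets some $K_\pi$. By Theorem 3, testing all circles takes $O(N^{d-1}\log^4N)$ time.

*Parametric search* [16]. The test depends on $\delta$ only through the types of the circles and intervals and the order of the endpoints. With Batcher's sorting network (see [9]), these are determined by $O(\log^2N)$ rounds of $O(N^{d-1})$ comparisons each. A comparison is a semialgebraic condition on $\delta$ of constant complexity. Its outcome can change only at $O(1)$ breakpoints, which are computable in constant time.

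Maintain numbers $\alpha<\rho(c)\le\beta$, starting with $\alpha=0$ and $\beta=\infty$. In each round, sort the breakpoints that lie in $(\alpha,\beta)$ and do a binary search among them with $O(\log N)$ tests. Afterwards, every comparison of the round has a constant outcome on the open interval $(\alpha,\beta)$. Continue with these outcomes.

After the last round, the test gives the same answer throughout $(\alpha,\beta)$. That answer is no, since it is no just above $\alpha$. Hence $\rho(c)=\beta$. We used $O(\log^3N)$ tests in total. ∎

For $d\ge2$, Theorem 2 follows from Lemma 7 and (5). For $d=1$, we test whether $\delta^*\le\delta$ by one such sweep over the intervals $[c_v-\delta,c_v+\delta]$. The same parametric search then finds $\delta^*$ in $O(N\log^7N)$ time. ∎

## 5. The plane: proof of Theorem 1

To remove the logarithmic factors, we recurse over regions of the plane instead of intervals of time. Only $O((N/k)^2)$ regions will have about $k$ terminals. So the total cost is $O(N^2)$ if a refinement costs polynomially less than $k^2$. Sketches achieve this for large $k$, and the next lemma does so for small $k$.

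### 5.1 Few terminals

Let $\theta=\max(1,\lfloor\frac12\sqrt{\log N}\rfloor)$. A Boolean matrix is *tiled* if it is stored as $\theta\times\theta$ blocks, one block per word.

**Lemma 8.** After $O(N)$ preprocessing, the following holds for $k=|T|=O(\log^{6/5}N)$. Given the tiled matrix $M$ of $\to_X$ on $T$ and sets $Y,T'\subseteq T$, the tiled matrix of $\to_{X\cup Y}$ on $T'$ can be computed in $O(k^{7/4}\log k)$ time.

*Proof.* Tabulate the Boolean products of all $2^{2\theta^2}=O(\sqrt N)$ pairs of blocks. Since $\theta=\Omega(k^{5/12})$, two tiled matrices of order at most $k$ can then be multiplied in $O(\lceil k/\theta\rceil^3)=O(k^{7/4})$ time.

Let $E$ be the diagonal indicator matrix of $Y$, and let $Z$ be the $0/1$ matrix that selects the rows in $T'$. Both can be built in tiled form in $O(k+\lceil k/\theta\rceil^2)$ time. Cutting paths at their interior vertices in $Y$ shows that the required matrix is

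$$Z\,M\,(\mathrm{Id}+EM)^k\,Z^{\mathsf T}.$$

Repeated squaring evaluates this with $O(\log k)$ products. ∎

### 5.2 A hierarchy of cells

Fix $0<\delta<\infty$. Let $D_v$ be the open disk of radius $\delta$ centered at $c_v$, and let $\Gamma_v$ be its boundary. Circles may coincide, and we count them with multiplicity.

A *cell* is a nonempty open set $\{(x,y):x_1<x<x_2,\ f_1(x)<y<f_2(x)\}$ with $f_1<f_2$ on $(x_1,x_2)$. The graphs of $f_1$ and $f_2$, called its *bottom* and *top*, are arcs of upper or lower halves of the circles. Any of the four bounds may be infinite. A circle *crosses* a cell if it meets this open set.

The next lemma is a randomized form of Chazelle's hierarchical cuttings [7]. We include the proof to cover coinciding circles and other degeneracies.

**Lemma 9.** There is a constant $a\ge2$ with the following property. Put $k_i=N/a^i$, and let $i^*$ be the first index with $k_{i^*}<1$. One can generate a random tree of cells with levels $0,\dots,i^*$ and root $\mathbb R^2$ such that:

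1. Each cell at a level $i<i^*$ has $O(1)$ children. They are pairwise disjoint subcells whose closures cover it.
2. Each cell at level $i$ is crossed by at most $k_i$ circles.
3. The expected number of cells at level $i$ is $O((N/k_i)^2)$.
4. Given a cell at level $i<i^*$ and its list of crossing circles, its children and their lists can be computed in $O(k_i)$ expected time.

*Proof.* Cells and circles have constant description complexity, so the $\varepsilon$-net theorem [12] gives an absolute constant $A\ge1$ with the following property. Let $0<\varepsilon<1$, and draw at least $A\varepsilon^{-1}\log(2/\varepsilon)$ independent uniform samples from a multiset of $k$ circles. Then, with probability at least $1/2$, every cell crossed by more than $\varepsilon k$ of these circles is crossed by a sampled circle. Until $a$ is fixed below, all implied constants are independent of $a$.

Let $\Delta$ be a cell at level $i$ that is crossed by $k\le k_i$ circles. If $k\le k_{i+1}$, make $\Delta$ its own only child. Otherwise draw

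$$\sigma=\lceil A(k/k_{i+1})\log(2a)\rceil=O(a\log a)$$

of its crossing circles. Form the vertical decomposition of $\Delta$ by the upper and lower halves of the sampled circles. It has $O(\sigma+\chi)$ cells, where $\chi\le\sigma^2$ is the number of points of $\Delta$ on two distinct sampled circles. No sampled circle crosses any of these cells.

Take $\varepsilon=k_{i+1}/k\ge1/a$. With probability at least $1/2$, every new cell is crossed by at most $k_{i+1}$ circles. Resample until this holds. For constant $a$, this gives properties 1, 2 and 4.

For property 3, let $x_\Delta$ count the triples $(u,v,p)$ with $\Gamma_u\ne\Gamma_v$ and $p\in\Gamma_u\cap\Gamma_v\cap\Delta$. The cells of one level are disjoint, so their values $x_\Delta$ sum to at most $2N^2$. In one trial,

$$\mathbb E\chi\le(\sigma/k)^2x_\Delta=O(x_\Delta\log^2a/k_{i+1}^2).$$

Conditioning on success at most doubles this bound. So the expected number $n_i$ of cells at level $i$ satisfies

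$$n_{i+1}\le A'\bigl(n_i\,a\log a+a^{2(i+1)}\log^2a\bigr)$$

for an absolute constant $A'\ge1$. Choose $a$ with $A'a\log a\le a^2/2$. Since $n_0=1$, induction gives $n_i\le2A'a^{2i}\log^2a=O((N/k_i)^2)$. ∎

### 5.3 Testing all points at once

**Lemma 10.** Given $0<\delta<\infty$, the set $\{c\in\mathcal C:\rho(c)<\delta\}$ can be computed in $O(N^2)$ expected time and $\tilde O(N)$ space.

*Proof.* Generate the tree of Lemma 9 depth first. Give each cell $\Delta$ the state

$$X_\Delta=\{v:\Delta\subseteq D_v\},\qquad T_\Delta=\{s,t\}\cup\{v:\Gamma_v\text{ crosses }\Delta\}.$$

The root has state $(\emptyset,V)$. A cell is connected, so it lies inside or outside every circle that does not cross it. Hence the state of a child $\Delta'$ is the refinement given by $Y=\{v\in T_\Delta:\Delta'\subseteq D_v\}$ and $T'=T_{\Delta'}$. A cell at level $i$ has at most $k_i+2$ terminals.

*Running time.* Let $i_0$ be the first level with $k_{i_0}\le\log^{6/5}N$, and put $\kappa=k_{i_0}=\Theta(\log^{6/5}N)$. Maintain sketches down to level $i_0$. There, convert each sketch into a tiled matrix. Use Lemma 8 on the remaining levels.

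By Proposition 4(b), Proposition 4(c) and Lemma 8, the expected costs of these three stages are, up to constant factors,

$$\sum_{i<i_0}\Bigl(\frac N{k_i}\Bigr)^2k_i\log^2k_i\log N=O\Bigl(N^2\,\frac{\log^2\kappa\,\log N}{\kappa}\Bigr)=O(N^2),$$

$$\Bigl(\frac N\kappa\Bigr)^2\bigl(\kappa\log^2\kappa\log N+\kappa^2\bigr)=O(N^2),$$

$$\sum_{i_0\le i<i^*}\Bigl(\frac N{k_i}\Bigr)^2k_i^{7/4}\log k_i=N^2\sum_{i_0\le i<i^*}\frac{\log k_i}{k_i^{1/4}}=O(N^2).$$

In the sums we used that the $k_i$ form a geometric sequence with $k_i\ge1$ for $i<i^*$. These costs dominate the cost of generating the cells. The space is $\tilde O(N)$, since we store data only for the cells on one root-to-leaf path and their children.

*Output.* No circle crosses a leaf cell. Call a leaf $\Delta$ *good* if $\Delta\subseteq D_s\cap D_t$ and $s\to_{X_\Delta}t$. Given the leaf's matrix, this takes constant time to check. For any $\tau\in\Delta$, the leaf is good exactly when the open disk of radius $\delta$ centered at $\tau$ is feasible.

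For each good leaf, mark the centers of the circles that carry its top and bottom. We claim that $c$ is marked if and only if $\rho(c)<\delta$. Let $D$ be the open disk of radius $\delta$ centered at $c$, and let $\Gamma$ be its boundary.

Suppose a good leaf $\Delta$ has its top or bottom on $\Gamma$. Choose a point $\tau$ of that arc that lies on no circle distinct from $\Gamma$. Every $v\in X_\Delta$ satisfies $\|c_v-\tau\|\le\delta$, with equality only if $c_v=c$. Shrink the closed disk of radius $\delta$ centered at $\tau$ slightly, by a homothety centered at $c$. It still contains $c_v$ for every $v\in X_\Delta$, so it is feasible. Hence $\rho(c)<\delta$.

Conversely, suppose $\rho(c)<\delta$. Enlarge a witnessing disk to radius $\delta$ by a homothety centered at $c$, and let $\tau\in\Gamma$ be the new center. Every point of the original disk other than $c$ is now at distance less than $\delta$ from $\tau$. Since $\mathcal C$ is finite, $\tau$ has an open neighborhood $\Omega$ such that, for every $\tau'\in\Omega\cap D$, the open disk of radius $\delta$ centered at $\tau'$ is feasible.

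The closures of the finitely many leaves contained in $D$ cover $D$, and hence also $\Gamma$. So one of these leaves, say $\Delta$, has infinitely many points of $\Gamma\cap\Omega$ on its boundary. A vertical line, or a circle distinct from $\Gamma$, meets $\Gamma$ at most twice. Therefore the top or bottom of $\Delta$ lies on $\Gamma$. Moreover $\Delta$ meets $\Omega\cap D$, so it is good. Hence $c$ is marked. ∎

### 5.4 The algorithm

1. Draw $\sigma=\lceil\sqrt N\rceil$ independent uniform samples from $\mathcal C$, and compute $\rho$ for each by Lemma 7.
2. Let $\delta$ be the minimum of these values and $\max_v\|c_v-c_s\|$.
3. Compute $\mathcal C'=\{c\in\mathcal C:\rho(c)<\delta\}$ by Lemma 10.
4. Compute $\rho(c)$ for every $c\in\mathcal C'$ by Lemma 7. Return the minimum of these values and $\delta$.

The value $\delta$ is the radius of a feasible closed disk, so $0<\delta^*\le\delta<\infty$. By (5), the algorithm always returns $\delta^*$.

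To bound $|\mathcal C'|$, order $\mathcal C$ by $\rho$, breaking ties arbitrarily. The $j$-th point can belong to $\mathcal C'$ only if none of the first $j$ points is sampled. Therefore

$$\mathbb E|\mathcal C'|\le\sum_{j=1}^{|\mathcal C|}\Bigl(1-\frac j{|\mathcal C|}\Bigr)^\sigma\le\frac{|\mathcal C|}{\sigma+1}\le\sqrt N.$$

Steps 1 and 4 thus take $O(N^{3/2}\log^7N)$ expected time, and Step 3 takes $O(N^2)$ expected time. The total is $O(N^2)=O(m^2n^2)$, and every step uses $\tilde O(N)$ space. This proves Theorem 1. ∎
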